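\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\cL{\mathcal L}
\newcommand\cK{\mathcal K}
\newcommand\cJ{\mathcal J}
\newcommand\cS{\mathcal S}
\newcommand\cZ{\mathcal Z}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\ve{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\title{Convex Bernoulli billiards in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We round off $d-1$ codimension-two edges of a $d$-dimensional box with quarter cylinders. We prove that the billiard in the resulting convex body has non-zero Lyapunov exponents and is Bernoulli, both as a map and as a flow. Convex tables with these properties were previously known in dimensions two and three.
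\end{abstract}

\maketitle

\section{Introduction}

The walls of a convex billiard table can only focus a beam of trajectories. Bunimovich \cite{Bu} discovered that in the plane such a billiard may nevertheless be hyperbolic and ergodic, because a beam that has passed its focal point spreads again. Whether this can happen in every dimension has been a natural question ever since.

The obstacle is astigmatism: a mirror focuses with different strengths in different directions. Wojtkowski \cite{W1} showed that spherical caps can create linearly stable orbits. Bunimovich and Rehacek \cite{BR1,BR2} used sufficiently small caps to construct hyperbolic and ergodic billiards in all dimensions, but their tables are not convex. Papenbrock \cite{P1} proposed a convex table in $\R^3$ with two cylindrical caps, and Bunimovich and Del Magno proved that tables of this type are hyperbolic \cite{BD1} and Bernoulli \cite{BD2}. This settled the question in dimension three. Wojtkowski \cite{W2} placed the example in a general framework for proving hyperbolicity. Other convex tables with cylindrical walls have been studied numerically and through their periodic orbits \cite{P2,GS}, and some of them have stable regions. Recent related results are the strictly convex planar ergodic tables of Fan and Hasselblatt \cite{FH}, and the Bernoulli geodesic flows on products of spheres that Burns, Gedeon and Ruan \cite{BGR} build from focusing tubes. As far as we know, no convex table of dimension greater than three has been shown to be Bernoulli.

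In this article we give such a table in every dimension. It is a box in which, for each $i$, the edge where the $i$-th coordinate is maximal and the $(i+1)$-th is minimal has been rounded. Assembling a table from planar pieces that share a coordinate, and the invariant cones that come with it, go back to \cite{P1,BD1,W2}. Our main contribution is the ergodic theory of an arbitrarily long chain of such pieces.

Let us comment on the hypotheses. Every one of the $d-1$ roundings is needed, since omitting one gives a product table, which is not ergodic. The only other assumption, \eqref{eq:sep} below, keeps the full cylinders of neighbouring roundings apart. Cylinders that are not neighbours do intersect. Consequently, for $d\ge4$, a beam can enter one focusing region before it has left another, and there may be no moment at which it is dispersing in all directions.

The proof has three ingredients. The first deals with the difficulty just mentioned. On the linear level, a series of collisions with a circular arc can be replaced by two dispersing kicks and a free flight \emph{of the same duration}. In the plane this is a form of the classical rewriting of Bunimovich's continued fractions, see \cite[Chapter 8]{CM}. Since the duration is unchanged, the replacement can be made in all planes at once, and it produces a convex function of time.

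The second is a Growth Lemma, which says that expansion outweighs the cutting of invariant manifolds by singularities. It is a version of the tail bound of Sinai and Chernov \cite{SC,KSS2}; see also \cite{Ch,BBT} for growth estimates and their use in local ergodicity. We need only a weak form of the Chernov--Sinai Ansatz, which involves one bond of the chain at a time. We deduce local ergodicity by showing that the relevant functions have bounded variation and no jumps.

The third is an induction on the dimension, in the spirit of the ball-avoiding arguments of Kr\'amli, Sim\'anyi and Sz\'asz \cite{KSS1} and of the work \cite{BLPS} on chains of discs.

Section \ref{sec:setting} defines the tables, and Section \ref{sec:main} states the theorem and the results we quote. Section \ref{sec:jacobi} treats the linearized dynamics, and Section \ref{sec:dec} the trajectories that miss a rounded edge. Hyperbolicity is proved in Section \ref{sec:hyp}, the Growth Lemma in Section \ref{sec:growth}, and local ergodicity in Section \ref{sec:local}. The proof is completed in Section \ref{sec:K}. We end with an example.

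\section{Setting}\label{sec:setting}

Let $d\ge2$ and $n=d-1$. Fix positive numbers $L_1,\dots,L_d$ and $r_1,\dots,r_{d-1}$, put $r_0=r_d=0$, and assume that
\begin{equation}\label{eq:sep}
2r_{i-1}+2r_i<L_i,\qquad 1\le i\le d.
\end{equation}
An index $i\in\{1,\dots,d-1\}$ is called a \emph{bond}, and $\pi_iq=(q_i,q_{i+1})$ is the $i$-th \emph{pair} of coordinates of $q\in\R^d$. With $z_+=\max\{z,0\}$, set
\[
g_i(q)=(q_i-L_i+r_i)_+^2+(r_i-q_{i+1})_+^2 .
\]
Our table is
\[
\Omega=\{q\in\R^d:\ q_1\ge0,\ q_d\le L_d,\ g_i(q)\le r_i^2\text{ for every bond }i\}.
\]
It is a convex body contained in $\prod_i[0,L_i]$. Its \emph{walls} are the $C^1$ hypersurfaces $\{q_1=0\}$, $\{q_d=L_d\}$ and $\{g_i=r_i^2\}$. In the plane of the $i$-th pair, the last of these consists of an open quarter circle $A_i$ and two half-lines, which meet $A_i$ at the \emph{junctions} $(L_i,r_i)$ and $(L_i-r_i,0)$. Let $D_i$ be the closed disc whose boundary contains $A_i$.

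Condition \eqref{eq:sep} has two consequences. Near any point of $\Omega$, the walls through that point depend on disjoint sets of coordinates. In particular they are orthogonal, and a particle that hits several walls at once is reflected in each of them. Moreover, while the $i$-th pair is in $D_i$, it moves as a planar billiard independently of the other coordinates, and the pairs $i\pm1$ are outside their discs.

\begin{defin}
A collision with $\{g_i=r_i^2\}$ is \emph{curved} if $\pi_iq\in A_i$, and \emph{singular} if $\pi_iq$ is a junction. All other collisions are \emph{flat}. A trajectory is \emph{regular} on a time interval if it has no singular collision there. A bond is \emph{active} on an interval if it has a curved collision there. If no interval is named, we mean $\R$.
\end{defin}

A flat or singular collision simply reverses one component of the velocity. Write $M^\circ=\inte\Omega\times S^{d-1}$.

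\begin{lem}\label{lem:flow}
Every $x\in M^\circ$ has a trajectory $q_x(t)$, $t\in\R$, whose collisions are transversal and do not accumulate. On bounded time intervals, the trajectory and its collisions with each wall depend continuously on $x$, and smoothly if the trajectory is regular. A pair that lies in its disc is either at rest forever, or leaves the disc in finite time in both time directions.
\end{lem}

\begin{proof}
Transversality follows from convexity. Near any point the motion splits into single coordinates and planar billiards in the regions $\{g_i\le r_i^2\}$. In such a planar billiard $v_i$ can only decrease and $v_{i+1}$ can only increase, so each half-line is hit at most once. Consecutive collision points on the closed arc advance along $\partial D_i$ by a fixed angle, of modulus in $(0,\pi]$. They cannot jump over the remaining three quarters of the circle, so there are finitely many of them. This excludes accumulation and proves the last assertion. The dependence on $x$ follows from transversality and the local splitting.
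\end{proof}

Let $M$ be the space of these trajectories and their time shifts, with the topology of locally uniform convergence. The billiard flow $\Phi^t$ on $M$ preserves the normalized Liouville measure $\mu$. Since $\Omega$ is convex, we may regard the collision map $T$ as acting on the space $\cL$ of oriented lines that meet $\inte\Omega$. It preserves the normalized symplectic volume $\nu$, and $\Phi^t$ is its suspension under the length of the chord. We denote by $G\subset M$ the open invariant set of trajectories on which every bond is active.

\section{Statement of the main results}\label{sec:main}

\begin{thm}\label{thm:main}
Let $d\ge2$ and assume \eqref{eq:sep}. Then all $2d-2$ Lyapunov exponents of $T$ are non-zero almost everywhere. Moreover, the map $(T,\nu)$ and the flow $(\Phi^t,\mu)$ are Bernoulli. In particular they are ergodic and mixing, and have the K-property.
\end{thm}

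\begin{cor}
For every $d\ge2$, every box in $\R^d$ is a Hausdorff limit of convex bodies, bounded by finitely many pieces of hyperplanes and circular cylinders, whose billiards are completely hyperbolic and Bernoulli.
\end{cor}

We use the Pesin theory of maps with singularities. Let $\Gamma$ consist of $\partial\cL$ and of the lines whose chord has an endpoint on two walls or over a junction. Off $\Gamma$, the maps $T^{\pm1}$ and the chord length are analytic. All these objects are semialgebraic, and $\Gamma$ is compact and nowhere dense. Hence the $\ve$-neighbourhood of $\Gamma$ has measure $O(\ve^a)$ for some $a>0$. By the \L ojasiewicz inequality \cite[\S2.6]{BCR}, the first two derivatives of $T^{\pm1}$ and of the chord length are $O(\dist(\cdot,\Gamma)^{-b})$ for some $b>0$. These are the Katok--Strelcyn conditions, under which the following holds.

\begin{thm}[\cite{KS} for (a) and (b), \cite{CH} for (c)]\label{thm:pesin}
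Suppose that all Lyapunov exponents of $T$ are non-zero almost everywhere.
\begin{enumerate}
\item[(a)] Almost every $\ell\in\cL$ lies in a local stable manifold $W^s(\ell)$. This is an $n$-dimensional $C^1$ disc of measurable size, whose forward images avoid $\Gamma$ and whose tangent vectors satisfy $|DT^kw|\le C(\ell)e^{-c(\ell)k}|w|$ for $k\ge0$, with $c(\ell)>0$.
\item[(b)] These discs form an absolutely continuous family. A null subset of $\cL$ meets almost every $W^s(\ell)$ in a set of zero $n$-volume. If $E$ has zero $n$-volume in an $n$-dimensional $C^1$ submanifold, then the set of $\ell$ for which $W^s(\ell)$ meets that submanifold transversally at a point of $E$ is null.
\item[(c)] If $T$, respectively $\Phi^t$, has the K-property, then it is Bernoulli.
\end{enumerate}
Statements (a) and (b) also hold for $T^{-1}$ and the local unstable manifolds.
\end{thm}

\section{Jacobi fields}\label{sec:jacobi}

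A \emph{Jacobi field} along a trajectory is a solution $J(t)\in\R^d$ of the linearized equations of motion such that $J$ and $J'$ are orthogonal to the velocity $v$. It is affine between collisions, and at a collision $J$ is reflected in the same way as $v$. At a singular collision we linearize as though the wall were flat. Every trajectory then carries a $2n$-dimensional space of Jacobi fields. Functions of time are taken right-continuous.

Near $(q_0,v_0)\in M^\circ$ we use coordinates $(u,t)$, where $u=(\xi,\eta)\in v_0^\perp\times v_0^\perp$ and
\[
v=\eta+\sqrt{1-|\eta|^2}\,v_0,\qquad q=q_0+\xi+tv .
\]
The section $\{t=0\}$ is identified with an open subset of $\cL$, on which $\nu$ is a multiple of $d\xi\,d\eta$. We have $v\cdot dq=dt+\zeta$, where $\zeta=\eta\cdot d\xi$. A \emph{lift} of a $C^1$ path $u(\sigma)$ in the section is a path $x_\sigma=(u(\sigma),t(\sigma))$ with $t'=-\zeta(u')$. Where the trajectories are regular, $\partial_\sigma q_{x_\sigma}(t)$ is then a Jacobi field. Through initial conditions, this identifies vectors $w$ tangent to the section with Jacobi fields $J_w$.

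\subsection{Convexity}
When the $i$-th pair moves, write $\pi_iv=se$ with $s>0$ and $|e|=1$. Let $e^\perp$ be $e$ rotated by $+\pi/2$, viewed also as a vector in $\R^d$, and put $j=\langle J,e^\perp\rangle$.

A \emph{passage} of the bond $i$ is a time interval $[t_-,t_+)$ during which the pair runs through chords $p_0p_1,\dots,p_mp_{m+1}$ of $D_i$, where $m\ge1$, $p_1,\dots,p_m\in A_i$ and $p_0,p_{m+1}\notin A_i$. Every curved collision belongs to one passage. During a passage $s$ is constant and all chords have the same length $2a$. Put
\[
y_\pm=j(t_\pm),\qquad \lambda=\frac{sm}{a(m+1)},
\]
where the values at $t_\pm$ are limits from inside the passage. Let $y(t)$ be the affine function with $y(t_\pm)=y_\pm$. Define
\[
Y=J+\sum(y-j)e^\perp,\qquad Q=\langle Y,Y'\rangle,
\]
where the sum is over the passages in progress. These take place in mutually orthogonal planes.

\begin{lem}[Convexity Lemma]\label{lem:convex}
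The function $|Y|^2$ is convex, with derivative $2Q$. The function $Q$ jumps by $\lambda y_\pm^2$ at the ends of each passage, and otherwise grows continuously at rate $|Y'|^2$. During a passage,
\begin{equation}\label{eq:j}
|j|\le\max|y_\pm|,\qquad |j'|\le2\lambda\max|y_\pm|.
\end{equation}
For $t<\tilde t$, the maps $J\mapsto(Y(t),Y'(t))$ and $J\mapsto(Y(t),Y(\tilde t))$ are isomorphisms onto $v(t)^\perp\times v(t)^\perp$ and $v(t)^\perp\times v(\tilde t)^\perp$ respectively.
\end{lem}

\begin{proof}
The angular coordinates of $p_0,\dots,p_{m+1}$ on $\partial D_i$ form an arithmetic progression. So do their variations $\varphi_0,\dots,\varphi_{m+1}$. Projecting the variation of $p_k$ on $e^\perp$, we see that along the chord $p_kp_{k+1}$ the function $j$ goes from $-a\varphi_k$ to $a\varphi_{k+1}$, in time $2a/s$. Thus $y_-=-a\varphi_0$, $y_+=a\varphi_{m+1}$, and
\[
j'=\frac{s(\varphi_k+\varphi_{k+1})}2\ \text{ on that chord},\qquad
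y'=\frac{s(\varphi_0+\varphi_{m+1})}{2(m+1)} .
\]
This gives \eqref{eq:j}. Substituting $\varphi_{k+1}-\varphi_k=(\varphi_{m+1}-\varphi_0)/(m+1)$, we obtain
\[
y'-j'(t_-)=\lambda y_-,\qquad j'(t_+)-y'=\lambda y_+ .
\]
So $|Y|$ is continuous at $t_\pm$, and $Q$ has the stated jumps. The component $\langle J,e\rangle$ is affine throughout the passage, because it is continuous at collisions and its slope is the variation of $s$. Hence curved collisions change neither $|Y|$ nor $Q$. Nor do the other reflections, which reverse one component of both $Y$ and $Y'$. At all remaining times $Y''=0$. This proves the first two assertions.

Both $Y$ and $Y'$ are orthogonal to $v$. If they vanish at $t$, then $y_\pm=0$ for the passages in progress, so $J(t)=J'(t)=0$ by \eqref{eq:j}. If $Y(t)=Y(\tilde t)=0$, then $Y=0$ on $[t,\tilde t]$ by convexity. Thus both maps are injective, and the dimensions agree.
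\end{proof}

\subsection{Neutral fields}
A vector function $Z(t)$ along a finite piece of trajectory is \emph{neutral} if it is constant between collisions, is reflected at collisions, and $\pi_iZ$ is parallel to $\pi_iv$ at every curved collision of every bond $i$.

\begin{lem}\label{lem:neutral}
Let $Z$ be neutral on a bounded interval. If the bond $i$ is active there, then $\pi_iZ=c_i\pi_iv$ on the whole interval, for a constant $c_i$. If all bonds are active there, then $Z$ is a multiple of $v$.
\end{lem}

\begin{proof}
Label each curved collision by the number $c$ such that $\pi_iZ=c\,\pi_iv$ just before and just after it. Between curved collisions that involve the coordinate $k$, both $|v_k|$ and any relation $Z_k=cv_k$ are preserved. If two consecutive such collisions belong to different bonds, then $q_k$ has moved between them. So $v_k\ne0$, and the two labels agree.

Suppose that some curved collision has a label different from the label $c$ of the previous curved collision of its own bond. Take the earliest one, and let $i$ be its bond. Of the curved collisions of the bond $i-1$ between these two, the first has label $c$ by the preceding paragraph, and the others by minimality. So $Z_i=cv_i$ still holds at the later collision. Likewise $Z_{i+1}=cv_{i+1}$, a contradiction.

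Hence each active bond has a single label, and neighbouring active bonds have the same label. Both assertions follow.
\end{proof}

\begin{lem}\label{lem:limit}
Let $x_k\to x$ in $M$ and $\tau_0<\tau_1<\tau_2<\tau_3$. Suppose that $x$ has no collision at $\tau_1$ or $\tau_2$, and that each pair of $x$ is outside its disc at some time in $(\tau_0,\tau_1)$ and at some time in $(\tau_2,\tau_3)$. Let $J_k$ be Jacobi fields along $x_k$, with $J_k(\tau_1)$ bounded and $Q_k(\tau_3)-Q_k(\tau_0)\to0$. Then there is a neutral field $Z$ along $x$ on $[\tau_1,\tau_2]$ such that, along a subsequence, $(J_k,J_k')\to(Z,0)$ at every non-collision time of this interval.
\end{lem}

\begin{proof}
For large $k$, the passages of $x_k$ that meet $[\tau_1,\tau_2]$ lie in $(\tau_0,\tau_3)$. By Lemma \ref{lem:flow} the normal speeds $sa/r_i$ at their collisions are bounded below, so their constants $\lambda$ are bounded above and below. Lemma \ref{lem:convex} shows that $j$ and $j'$ tend to zero uniformly on these passages, and that $\int_{\tau_1}^{\tau_2}|Y_k'|^2\to0$. Therefore $\int_{\tau_1}^{\tau_2}|J_k'|^2\to0$. If $J_k(\tau_1)$ converges, then $J_k$ converges to a field that is constant between collisions and reflected at collisions. It is neutral, since each curved collision of $x$ is a limit of curved collisions of $x_k$, at which $j\to0$.
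\end{proof}

\subsection{Singular trajectories}
Suppose that a trajectory hits a junction $p$ of the bond $i$ at time $t_*$. For nearby trajectories put
\begin{equation}\label{eq:psi}
\psi=\langle\pi_iq-p,e^\perp\rangle,
\end{equation}
evaluated just before the corresponding collision if $t_*>0$, and just after it if $t_*<0$. This is the signed distance between $p$ and the line on which the pair moves.

\begin{lem}\label{lem:sing}
In any section, the trajectories with at least two singular collisions lie in countably many submanifolds of codimension two. Suppose that the trajectory of $u$ has exactly one, at time $t_*$. Then $\psi$ is smooth near $u$. If $t_*>0$, then $d\psi_u$ does not vanish identically on any $n$-plane on which $Q(0)\ge0$. If $t_*<0$, the same holds for $n$-planes on which $Q(0)\le0$.
\end{lem}

\begin{proof}
Fix a bounded time interval and the kinds (curved, flat or singular) of the successive collisions with each wall in it. Countably many such choices suffice. Near one trajectory with these data, all the others are trajectories of the smooth dynamics in which the singular collisions take place on the extended flat walls. For that dynamics each function \eqref{eq:psi} is smooth, and at the given trajectory
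\[
d\psi(w)=\pm j(t_*)=\pm\langle Y(t_*),e^\perp\rangle,
\]
because $t_*$ is not interior to a passage of its own bond. By Lemma \ref{lem:convex}, two different singular collisions give linearly independent differentials. If they are simultaneous, this is because their vectors $e^\perp$ are orthogonal. The first assertion follows.

Let $t_*>0$ and $Q(0)\ge0$. Then $|Y|$ is nondecreasing on $[0,t_*]$, so $Y(t_*)=0$ implies $w=0$. Hence $w\mapsto Y(t_*)$ maps the given $n$-plane onto $v(t_*)^\perp$, which contains $e^\perp$. The case $t_*<0$ is symmetric.
\end{proof}

\section{Decoupled motion}\label{sec:dec}

We prove Theorem \ref{thm:main} by induction. From now on we assume it in all dimensions $d'$ with $2\le d'<d$, which is no assumption if $d=2$.

A \emph{block} is an interval $I\subsetneq\{1,\dots,d\}$. It is \emph{long} if $|I|\ge2$. The lengths $L_k$, $k\in I$, and the radii of the bonds inside $I$ define a table $\Omega_I$ satisfying \eqref{eq:sep}. For $|I|=1$ it is a segment. We write $M_I^\circ$ and $G_I$ for the corresponding sets.

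A nonempty set of bonds cuts $\{1,\dots,d\}$ into blocks, and the \emph{decoupled motion} is the billiard in the product of their tables. If these bonds are inactive on a trajectory in $\Omega$, then it is also a decoupled trajectory. It never enters the open sets $O_i=\{g_i>r_i^2\}$, although for each cutting bond $i$ the set $O_i$ meets the interior of the product table.

Let $I,I'$ be adjacent blocks, moving with fixed positive speeds. Call a point of the product of their phase spaces \emph{typical} if its decoupled trajectory visits every nonempty open set at arbitrarily large positive and negative times. Typicality is preserved when the two blocks are shifted in time separately.

\begin{lem}\label{lem:typical}
Almost every point is typical if one of the two blocks is long. The same holds if $I=\{i\}$, $I'=\{i+1\}$, and $|v_i|/L_i$, $|v_{i+1}|/L_{i+1}$ are incommensurable.
\end{lem}

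\begin{proof}
In the first case the flow is the product of a mixing flow and an ergodic one. In the second it is an irrational linear flow on a torus. So it is ergodic, for a measure of full support.
\end{proof}

For a junction $p$ of the bond $i$, let $\cJ_p=\{(q,v)\in\Omega\times S^{d-1}:\pi_iq=p\}$, with its natural volume. Call a point of $\cJ_p$ \emph{good} if it lies on only one wall, all components of $v$ are non-zero, and the bond $i$ is active on its trajectory.

\begin{cor}\label{cor:active}
We have $\mu(G)=1$, and almost every point of $\cJ_p$ is good.
\end{cor}

\begin{proof}
Cut at the single bond $i$. A trajectory on which it is inactive is not typical, and Lemma \ref{lem:typical} applies for almost all speeds. This proves $\mu(G)=1$. Suppose the bond were inactive on a subset of $\cJ_p$ of positive volume. Shift the two blocks separately by small times. The resulting map has Jacobian $|v_iv_{i+1}|\ne0$ almost everywhere, so we would obtain a set of non-typical points of positive Liouville measure.
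\end{proof}

\section{Hyperbolicity}\label{sec:hyp}

Consider a trajectory in $G$ with at most one singular collision. None of its pairs is at rest forever. By Lemma \ref{lem:flow} we can choose the origin of time, and numbers $0<\tau_1<\tau_2<\tau$, with the following properties.
\begin{itemize}
\item All bonds are active on $(\tau_1,\tau_2)$, and this interval contains the singular collision if there is one.
\item Each pair is outside its disc at some time in each of the intervals $(-\tau,0)$, $(0,\tau_1)$ and $(\tau_2,\tau)$.
\item There is no collision at the times $0,\tau_1,\tau_2,\pm\tau$, and no pair is on the boundary of its disc at time $0$.
\end{itemize}
We call the phase point at time $0$ a \emph{base point}. Let $\Sigma$ be a small ball around it in the section. Positive constants $C,c$ may depend on the base point and change from line to line.

The passages in progress at time $0$ vary continuously with $u\in\Sigma$. Hence the value $Q(0)$ for the field $J_w$ at $u$ defines a continuous family of quadratic forms $Q_u(w)$. They have signature $(n,n)$ by Lemma \ref{lem:convex}. The collisions in $[-\tau,\tau]$ are bounded in number and uniformly transversal, so
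\begin{equation}\label{eq:bounded}
c|w|\le|J_w(t)|+|J_w'(t)|\le C|w|,\qquad |t|\le\tau.
\end{equation}
Call $w$ \emph{stable} if $J_w$ is bounded for $t\ge0$, and \emph{unstable} if it is bounded for $t\le0$. Then $Y$ is bounded on the same half-line. By convexity, $Q\le0$ on $[0,\infty)$ in the stable case, and $Q\ge0$ on $(-\infty,0]$ in the unstable case.

\begin{lem}\label{lem:hyp}
If $\Sigma$ is small enough, there are $\theta,\kappa\in(0,1)$ such that the following hold.
\begin{enumerate}
\item[(a)] $Q(\tau)-Q(0)\ge c|w|^2$ for every vector $w$ at every $u\in\Sigma$.
\item[(b)] Let $w$ be stable. Let $0=s_0<s_1<\cdots$ be the times at which the trajectory visits $\Sigma$, and let $w_k$ represent $J_w$ at time $s_k$. Then
\[
|w_k|+\sup_{t\ge s_k}\bigl(|J_w(t)|+|Y(t)|\bigr)\le C\theta^k|w| .
\]
The same holds for unstable vectors, with time reversed.
\item[(c)] In suitable linear coordinates $u=(u_+,u_-)\in\R^n\times\R^n$, stable vectors satisfy $|w_+|\le\kappa|w_-|$ and unstable vectors satisfy $|w_-|\le\kappa|w_+|$.
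\end{enumerate}
\end{lem}

\begin{proof}
If (a) failed, there would be unit vectors, at points tending to the base point, with $Q(\tau)-Q(0)\to0$. By Lemmas \ref{lem:limit} and \ref{lem:neutral}, a subsequence of $(J,J')(\tau_1)$ would tend to $(Z,0)$, with $Z$ both parallel and orthogonal to $v$. This contradicts \eqref{eq:bounded}.

Visits to $\Sigma$ are separated by a definite time, so the intervals $[s_l,s_l+\tau]$ have bounded overlap. For stable $w$, part (a) gives
\[
\sum_{l\ge k}|w_l|^2\le C|Q(s_k)|\le C|w_k|^2 .
\]
Hence these sums decay geometrically in $k$. For $t\ge s_k$ we have $|Y(t)|\le|Y(s_k)|\le C|w_k|$. The bound for $J_w$ follows from \eqref{eq:bounded} if $t\le s_k+\tau$. For larger $t$ it follows from \eqref{eq:j}, since every passage in progress began after $s_k$. For unstable $w$ the visits are $0=s_0>s_1>\cdots$. Those with $s_l\le s_k-\tau$ contribute at most $CQ(s_k)$ to the sum, and the boundedly many others are controlled by \eqref{eq:bounded}. The rest is unchanged.

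By (a), $Q_u(w)\le-c|w|^2$ for stable vectors, while $Q_u(w)\ge0$ for unstable ones. Take $c$ so small that $Q_0(w)+\frac c2|w|^2$ has signature $(n,n)$. After shrinking $\Sigma$, this form is at most $-\frac c4|w|^2$ on stable vectors and at least $\frac c4|w|^2$ on unstable vectors. Writing it as $|w_+|^2-|w_-|^2$ proves (c).
\end{proof}

\begin{prop}\label{prop:exponents}
All Lyapunov exponents of $T$ are non-zero almost everywhere.
\end{prop}

\begin{proof}
By Corollary \ref{cor:active}, countably many sections $\Sigma$ meet almost every trajectory. Almost every $u\in\Sigma$ returns with positive frequency in both time directions, at times $s_k$, $k\in\mathbb Z$. For $w\ne0$, Lemma \ref{lem:hyp}(a) gives $Q(\tau)>Q(0)$ and $Q(s_k+\tau)-Q(s_k)\ge c|Q(s_k)|$. So $|Q(s_k)|$ grows exponentially as $k\to+\infty$ if $Q(0)\ge0$, and as $k\to-\infty$ if $Q(0)<0$. The same is then true of $|w_k|$. A vector in an Oseledets space with exponent zero would grow subexponentially in both directions.
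\end{proof}

\section{The Growth Lemma}\label{sec:growth}

Theorem \ref{thm:pesin} is now available. We use the Euclidean norm of the coordinates $(u_+,u_-)$. Let $\Sigma'$ be a smaller ball around the base point, with closure in $\Sigma$. Let $R$ be the first return map to $\Sigma'$, which preserves $\nu$, and let $0=t_0<t_1<\cdots$ be the return times.

On the $k$-th flight we have $|J_w|\le C|DT^kw|$, and flights have bounded length. So the Jacobi fields of vectors tangent to $W^s(u)$ decay exponentially, and these vectors are stable. We shrink $W^s(u)$ to a graph in $\Sigma$ over a ball of radius $\rho(u)>0$ centred at $u_-$.

\begin{defin}
A \emph{stable disc of radius $\delta$ at $u\in\Sigma'$} is a $C^1$ graph $W\subset\Sigma$ through $u$, over the open ball of radius $\delta$ centred at $u_-$, with the following property. For some $N$ there is a continuous function $t(\cdot)$ on $W$, with $t(u)=t_N$, such that each $u'\in W$ is regular on $[0,t(u')]$ and $\Phi^{t(u')}u'\in W^s(R^Nu)$. Unstable discs are defined symmetrically.
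\end{defin}

Tangent vectors of stable discs are stable, so these graphs are $\kappa$-Lipschitz. Let $B^s_\delta$ be a measurable hull of the set of $u\in\Sigma'$ that have no stable disc of radius $\delta$. Let $\cS^+_H$ be the closed subset of $\Sigma$ formed by the trajectories with a singular collision in $[0,H]$. Define $B_\delta^u$ and $\cS_H^-$ by reversing time.

\begin{lem}[Growth Lemma]\label{lem:growth}
For small $\delta$ we have $\nu(B_\delta^s)\le C\delta$. Moreover, for every $\gamma>0$ there is $H$ such that, for all small $\delta$,
\[
\nu\{u\in B^s_\delta:\ \dist(u,\cS_H^+)>2\delta\}\le\gamma\delta .
\]
The same statements hold for $B_\delta^u$ and $\cS_H^-$.
\end{lem}

\begin{proof}
The two cases have the same proof, and we treat the stable one.

\emph{Step 1: the first obstruction.}
For almost every $u$, Poincar\'e recurrence lets us fix $N$ with $\theta^N/\rho(R^Nu)$ as small as we wish. Stable discs at $u$ with this $N$ exist for small radii. Any two of them agree over the smaller ball, because Poincar\'e maps along regular trajectories are local diffeomorphisms. Suppose that $u$ has no stable disc of radius $\delta$, and let $W$ be the largest one with this $N$.

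Consider a path in the closure of $W$ that lies over a radius, parametrized linearly by $\sigma\in[0,1]$. Let $x_\sigma$ be its lift starting at $u$, and let $J_\sigma$, $\sigma<1$, be the corresponding Jacobi fields. By Lemma \ref{lem:hyp}(b), $|J_\sigma(t)|\le C\delta$ for $t\ge0$. So all the trajectories $x_\sigma$ stay within $C\delta$ of that of $u$. For small $\delta$ they therefore cross $\Sigma$ within time $C\delta$ of each $t_k$. A second application of Lemma \ref{lem:hyp}(b) gives
\begin{equation}\label{eq:close}
|q_{x_\sigma}(t)-q_u(t)|\le\ve_k:=C\theta^k\delta\qquad\text{for }t\ge t_k .
\end{equation}
It also shows that the crossing near time $t_N$ lies within $C\theta^N\delta<\rho(R^Nu)/2$ of $R^Nu$. By continuity both statements extend to $\sigma=1$, and that crossing still lies in $W^s(R^Nu)$.

If all boundary points of $W$ were regular for $t\ge0$, the preimage of $W^s(R^Nu)$ would continue $W$ over a larger ball. So for one of the paths, $x_1$ hits a junction $p$ of some bond $i$ at a time $t_*>0$. Define $k$ by $t_k\le t_*<t_{k+1}$. Then $|\pi_iq_u(t_*)-p|\le\ve_k$.

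\emph{Step 2: the first estimate.}
Since $R$ is a first return map and preserves $\nu$, every measurable $A\subset M$ satisfies
\begin{equation}\label{eq:kac}
\int_{\Sigma'}\int_{t_k}^{t_{k+1}}1_A(\Phi^tu)\,dt\,d\nu(u)\le C\mu(A).
\end{equation}
The phase points with a pair within $2\ve$ of one of its junctions have measure $O(\ve^2)$, and for small $\ve$ they are far from $\Sigma$. A pair that comes within $\ve$ of a junction stays within $2\ve$ of it for a further time $\ve$. Hence the set of $u$ for which this happens during $[t_k,t_{k+1}]$ has measure at most $C\ve$. Taking $\ve=\ve_k$ and summing over $k$, we get $\nu(B^s_\delta)\le C\delta$.

\emph{Step 3: late obstructions.}
Choose $k_0$ so that the indices $k\ge k_0$ contribute at most $\gamma\delta/2$. If $t_*\le H-1$, then $\dist(u,\cS_H^+)\le2\delta$. It remains to show that for fixed $k<k_0$, $p$ and $\beta>0$, the points with $t_*>H-1$ have measure at most $C\beta\delta$ when $H$ is large and $\delta$ is small. Here $C$ must not depend on $\beta$.

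By Corollary \ref{cor:active} there is a compact set $\cK\subset\cJ_p$ of good points whose complement has volume less than $\beta$. If the $i$-th pair of a phase point $x$ is close to $p$, let $\hat x\in\cJ_p$ be obtained by replacing this pair with $p$. Consider first the points $u$ such that $\widehat{\Phi^tu}\notin\cK$ for all $t\in[t_*,t_*+\ve_k]$. They spend time $\ve_k$ in a set of measure at most $C\beta\ve_k^2$. By \eqref{eq:kac}, they have measure at most $C\beta\delta$.

We claim that for all the other points the pair passes within $\beta\delta$ of $p$ near time $t_*$, provided that $t_*$ is large and $\delta$ is small. Step 2 then finishes the proof. If the claim is false, there is a sequence of counterexamples with $\delta\to0$, $t_*\to\infty$ and $\Phi^{t_*}u\to x\in\cK$. For each of them choose any $\sigma\in[0,1)$. By \eqref{eq:close}, also $\Phi^{t_*}x_\sigma\to x$. For the fields $J_\sigma/\delta$, both $|J|$ and $|Y|$ are uniformly bounded on $[0,\infty)$, and $Q\le0$. By convexity, for every fixed $t$,
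\[
0\le-Q(t_*+t)\le\frac{|Y(0)|^2}{2(t_*+t)}\longrightarrow0 .
\]
Since $x$ is good, none of its pairs is at rest forever. So Lemma \ref{lem:limit} applies on an interval that contains both time $0$ and a curved collision of the bond $i$ along $x$. By Lemma \ref{lem:neutral}, every limit field has $\pi_iZ$ parallel to $\pi_iv$. Thus at time $t_*-h$, for a small fixed $h>0$, the field $J_\sigma$ satisfies $j=o(\delta)$ and $J_\sigma'=o(\delta)$.

Let $\psi(\sigma)$ be the quantity \eqref{eq:psi} for $x_\sigma$ at that time. Then $|\psi'(\sigma)|\le|j|+C|J'_\sigma|=o(\delta)$. This is uniform in $\sigma$, because $\sigma$ was chosen arbitrarily. Since $\psi(1)=0$, we get $\psi(0)=o(\delta)$. The line of the pair crosses the wall near $p$ with an angle bounded away from zero. So the collision point of $u$ is within $o(\delta)$ of $p$, a contradiction.
\end{proof}

\section{Local ergodicity}\label{sec:local}

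\begin{defin}
A continuous path $x_\sigma$, $0\le\sigma\le1$, in $M^\circ$ is \emph{stable} if $\sup_\sigma|q_{x_\sigma}(t)-q_{x_0}(t)|$ decays exponentially as $t\to+\infty$. It is \emph{unstable} if this happens as $t\to-\infty$. A bounded measurable function $f$ on an open set $V\subset M^\circ$ is \emph{saturated} if there is a set of full measure in $V$ such that $f(x_0)=f(x_1)$ for every stable or unstable path in $V$ with both endpoints in this set.
\end{defin}

Lifts of paths in stable discs are stable paths, and similarly for unstable discs. Note that a saturated function is not required to be invariant under the flow.

\begin{prop}\label{prop:local}
A saturated function on a connected open set $V\subset G\cap M^\circ$ is constant almost everywhere.
\end{prop}

We use two facts about a function $F$ of bounded variation on an open subset of $\R^{2n}$, see \cite[Lemma 3.76, Theorem 3.77]{AFP}. The measure $|DF|$ vanishes on $\cH^{2n-1}$-null sets. On a smooth hypersurface it equals $|F^+-F^-|\cH^{2n-1}$, where the one-sided approximate limits $F^\pm$ exist $\cH^{2n-1}$-almost everywhere.

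\begin{proof}
It suffices to prove that $f$ is almost everywhere constant near each point with at most one singular collision. Indeed, by Lemma \ref{lem:sing} the points where this fails then form a relatively closed set with zero Hausdorff measure in codimension one, and such a set does not disconnect $V$. The flow carries saturated functions on small neighbourhoods to saturated functions. We may therefore work in a flow box around a base point.

\emph{Step 1: the Hopf argument.}
Convolve $f(u,t)$ with a narrow smooth kernel in $t$. It is enough to show that all such convolutions are constant on a fixed smaller box, so we assume that $\partial_tf$ and $\partial_t^2f$ are bounded. By Fubini's theorem there is a set $E\subset\Sigma$ of full measure such that
\[
f(u',t)=f\Bigl(u,\,t+\int\zeta\Bigr)
\]
whenever $u,u'\in E$ are joined by a short path in a stable or unstable disc. The integral is taken along that path.

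Each disc is covered by countably many pieces that Poincar\'e maps carry diffeomorphically into a local manifold. So Theorem \ref{thm:pesin}(b) holds for discs as well. For almost every $u'$, almost every point of its unstable discs lies in $E$. Given such a $u'$, the stable discs of almost every $u$ avoid the remaining points. Consequently, for almost every pair $(u,u')$ the following is true. If a stable disc at $u$ and an unstable disc at $u'$, of radii at most $\delta$, intersect, then
\begin{equation}\label{eq:hopf}
\bigl|f(u',t)-f(u,t)-\partial_tf(u,t)\,\zeta_u(u'-u)\bigr|\le C\delta^2 .
\end{equation}
Since $\kappa<1$, there is $c_0\in(0,1)$ such that $\kappa$-Lipschitz graphs of radius $\delta$, one over $u_-$ and one over $u_+$, intersect whenever their centres are within $c_0\delta$.

\emph{Step 2: bounded variation.}
Fix $t$. Put $F=f(\cdot,t)$ and $B_\delta=B_\delta^s\cup B_\delta^u$, and consider the distribution $\omega=DF-\partial_tf\,\zeta$ on $\Sigma'$. Let $O\subset\Sigma'$ be open, $\cK\subset O$ compact and $\delta$ small. By \eqref{eq:hopf},
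\[
\int_{\cK}\bigl|F(u+h)-F(u)-\partial_tf\,\zeta_u(h)\bigr|\,du\le C\delta^2+C\nu(B_\delta\cap O)
\]
for almost all $h$ with $|h|\le c_0\delta$, and hence for all of them by continuity. Dividing by $\delta$, we obtain
\[
|\omega|(O)\le C\liminf_{\delta\to0}\delta^{-1}\nu(B_\delta\cap O).
\]
By the first estimate of the Growth Lemma, $F$ has bounded variation. A compact set of regular trajectories has, for each $H$, a neighbourhood at positive distance from $\cS_H^\pm$. By the second estimate it has zero $|\omega|$-measure. The trajectories with two or more singular collisions form an $\cH^{2n-1}$-null set. Thus $\omega$ is carried by the trajectories with exactly one singular collision. By Lemma \ref{lem:sing} these lie in countably many smooth hypersurfaces $\cZ=\{\psi=0\}$.

\emph{Step 3: absence of jumps.}
Suppose that $\omega\ne0$. Then some $\cZ$ contains a compact set $\cK$ of such trajectories, with $\cH^{2n-1}(\cK)>0$, on which $|F^+-F^-|\ge\Delta>0$. Here $F^\pm$ is the limit from the side $\pm\psi>0$. By Egorov's theorem we may assume that these approximate limits are uniform on $\cK$. We assume that the singular collision lies in the future. In the other case one exchanges stable and unstable.

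Scale $\psi$ so that $|d\psi|\le1$. By Lemma \ref{lem:sing} and compactness there is $b\in(0,1]$ such that, near $\cK$, the restriction of $d\psi$ to every tangent plane of an unstable disc has norm at least $b$. Put $\delta'=b\delta/16$. For each $H$, some neighbourhood of $\cK$ misses $\cS^-_H$ and meets $\cS_H^+$ only inside $\cZ$. By the Growth Lemma, the set
\[
X_\delta=B^u_\delta\cup\{u\in B^s_{\delta'}:\ \dist(u,\cZ)>2\delta'\}
\]
therefore has measure $o(\delta)$ within the $\delta$-neighbourhood of $\cK$.

There are at least $c\delta^{1-2n}$ disjoint balls of radius $\delta$ centred in $\cK$. In one of them, with centre $z$, the set $X_\delta$ has measure $o(\delta^{2n})$. So does the set on which $F$ differs by more than $\Delta/3$ from the limit $F^\pm(z)$ for its side. Call the remaining points of this ball \emph{admissible}.

For small $\delta$, the admissible points $u'$ with $|u'-z|<b\delta/8$ and $\psi(u')<0$ have positive measure. From such a point, follow the gradient of $\psi$ inside its unstable disc of radius $\delta$, for length $\delta/2$. This leads to a point $u^*$ with $\psi(u^*)\ge3b\delta/8$. The admissible points $u$ within $c_0\delta'$ of $u^*$ also have positive measure. They satisfy $\psi(u)>2\delta'$, so they have stable discs of radius $\delta'$, and these meet the unstable disc of $u'$. Now \eqref{eq:hopf} gives $|F(u)-F(u')|\le C\delta$, whereas admissibility gives $|F(u)-F(u')|\ge\Delta/3$. This is impossible for small $\delta$, so $\omega=0$.

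\emph{Step 4: conclusion.}
We have shown that $\partial_\eta f=0$ and $\partial_\xi f=\eta\,\partial_tf$ as distributions. Differentiating the second identity in $\eta$ gives $\partial_tf=0$. Hence $f$ is constant.
\end{proof}

\section{The K-property}\label{sec:K}

An \emph{orthant} is one of the $2^d$ connected open subsets of $M^\circ$ obtained by prescribing the signs of all components of the velocity.

\begin{prop}\label{prop:global}
If $d\ge3$, a saturated function $f$ on $M^\circ$ is almost everywhere constant on each orthant.
\end{prop}

\begin{proof}
Extend $f$ to all speeds by $f(q,v)=f(q,v/|v|)$. Let $\cF$ be the set of points of $\inte\Omega\times(\R\setminus\{0\})^d$ that have no neighbourhood on which $f$ is almost everywhere constant. Off the relatively closed set $\cF$ we use the locally constant version of $f$. We must show that $\cF$ is empty.

Otherwise choose $z\in\cF$ with the fewest inactive bonds, and let $S$ be the set of these bonds. By Proposition \ref{prop:local}, $S\ne\varnothing$. Activity is an open condition, so in a small neighbourhood $V$ of $z$ every point of $\cF$ has exactly $S$ as its set of inactive bonds. Cut the chain at $S$.

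Suppose first that no block is long, and take $V$ to be a product of two balls. By Lemma \ref{lem:typical}, or rather by minimality of irrational linear flows, the numbers $|v_k|/L_k$ are all commensurable on $\cF\cap V$. Such velocities lie on countably many lines. As $d\ge3$, the complement of these lines in a ball is connected and has full measure. So $f$ is almost everywhere constant on $V$, a contradiction.

Suppose now that there is a long block, and choose a bond $i\in S$ adjacent to one. For each long block $I$, the component of $z$ in $I$, scaled to unit speed, lies in $G_I$. We can therefore take
\[
V=P\times\prod_{I\text{ long}}V_I ,
\]
where $V_I\subset G_I\cap M_I^\circ$ is connected and open, and the connected open set $P$ parametrizes the speeds of the long blocks and the states of the other blocks. Let $U\subset V$ be the open set of points whose decoupled trajectory enters $O_i$. It is disjoint from $\cF$.

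Fix any $\mathbf p\in P$. By Lemma \ref{lem:typical}, at almost every point of the slice over $\mathbf p$ the two blocks adjacent to $i$ form a typical point. This remains true when one of them is a single coordinate whose state is fixed by $\mathbf p$, because time shifts act transitively on its phase space. The decoupled trajectory of such a point visits a fixed compact subset of $O_i$ at arbitrarily large positive and negative times.

Starting from such a point, move the component in one long block $I$ along a stable or unstable path in $V_I$. The whole path lies in $U$, so $f$ is constant along it. Hence, for almost all values of the other components, $f$ is saturated as a function on $V_I$. Apply Proposition \ref{prop:local} to each $\Omega_I$. By Fubini's theorem, $f$ equals a constant $c(\mathbf p)$ almost everywhere on the slice, and therefore on all of its intersection with $U$. This intersection is nonempty for every $\mathbf p$. Since $U$ is open and $f$ is locally constant on it, $c(\mathbf p)$ is locally constant, hence constant. This again contradicts $z\in\cF$.
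\end{proof}

Recall that the K-property is equivalent to triviality of the Pinsker algebra, taken for the time-one map in the case of a flow. This algebra is the same for an automorphism and its inverse. For any increasing generating sequence of finite partitions, it is generated by their tail algebras \cite[Chapter 18]{Gl}. We regard subsets of $\cL$ as subsets of $M^\circ$, by assigning to a phase point its line.

\begin{lem}\label{lem:pinsker}
The indicator of a set in the Pinsker algebra of $\Phi^1$, or of $T$, is saturated on $M^\circ$.
\end{lem}

\begin{proof}
By symmetry it suffices to consider stable paths. For $\Phi^1$, use the observables $\chi(x)=(q_x(t))_l$, with $t$ rational and $1\le l\le d$. They separate trajectories. For almost every $c$, the set $\{|\chi-c|<\ve\}$ has measure $O(\ve)$. Take the finite partitions generated by sets $\{\chi<c\}$, with $c$ in a countable dense set of such values. By the Borel--Cantelli lemma, almost every $x$ satisfies $|\chi(\Phi^kx)-c|\ge k^{-2}$ for all large $k$. So the two endpoints of a stable path starting at $x$ have itineraries that eventually agree. Off a null set, tail sets do not distinguish them. This property passes to almost everywhere limits, and hence to the Pinsker algebra.

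For $T$ we argue in the same way, with the components of $v$ and of $q-\langle q,v\rangle v$ as observables. We have to check that the $k$-th lines of the two endpoints are exponentially close. Let $b(\ell)$ be the distance from the midpoint of the chord of $\ell$ to $\partial\Omega$. By the \L ojasiewicz inequality $\log b$ is integrable, so $b(T^k\ell)$ decays subexponentially for almost every $\ell$. The time at which the $k$-th midpoint is reached grows linearly in $k$. For large $k$, all trajectories of a stable path are therefore straight, and exponentially close, on an interval of length $b(T^k\ell)$ around that time. So their lines are exponentially close. By Lemma \ref{lem:flow}, the number of earlier collisions, counted with multiplicity, is constant along the path. Thus these lines have the same index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The exponents were treated in Proposition \ref{prop:exponents}. By Theorem \ref{thm:pesin}(c) it remains to show that both Pinsker algebras are trivial. Their atoms are permuted by the maps $\Phi^t$ and by $T$ respectively.

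Let $d=2$. The points of $M^\circ$ whose last collision was curved form a connected open set $V\subset G$. By Lemma \ref{lem:pinsker} and Proposition \ref{prop:local}, $V$ lies in an atom of each algebra. It overlaps its image under $T$, and under $\Phi^t$ for small $t$. So these atoms are invariant. Almost every trajectory meets $V$, so they have full measure.

Let $d\ge3$. By Lemma \ref{lem:pinsker} and Proposition \ref{prop:global}, both algebras consist of unions of orthants. For small $t$, every orthant overlaps its image under $\Phi^t$. Some orthant also overlaps its image under $T$, since a nearly grazing collision in the middle of an arc changes no sign. So each algebra has an invariant atom. From any orthant, a set of trajectories of positive measure passes by one flat collision to any orthant that differs from it in one sign. An invariant atom therefore contains all orthants. This completes the induction.
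\end{proof}

\section{Example: a rounded cube}

Take $L_i=1$ and $r_i=r$ with $0<r<1/4$. Then \eqref{eq:sep} holds in every dimension, and Theorem \ref{thm:main} applies to
\[
\bigl\{q\in[0,1]^d:\ (q_i-1+r)_+^2+(r-q_{i+1})_+^2\le r^2,\ \ 1\le i<d\bigr\}.
\]
This billiard can also be read as a row of $d$ unit masses, each confined to its own unit cell. Two neighbours exchange energy only when both are within $r$ of the wall between their cells, and they do so through a convex hard constraint. For any number $d\ge2$ of particles, this chain is Bernoulli on every surface of positive energy.

\end{document}
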